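\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lemma}{Lemma}
\newtheorem{corl}{Corollary}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[2]{\lVert #1\rVert_{#2}}

\title{Conjugate Functions and Lipschitz Changes of Variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve Luzin's problem on absolutely continuous changes of variable for conjugate functions and conjugate series. For every continuous function $f$ on the circle there is a Lipschitz homeomorphism $h$, with absolutely continuous inverse, such that the conjugate series and the Fourier series of $f\circ h$ both converge uniformly. In general $h$ can be neither $C^1$ nor quasisymmetric. For real $f$, we find the exact relation between the Lipschitz constant of $h$ and the uniform bound that can be guaranteed for the conjugate function. The method also applies to other singular integrals.
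\end{abstract}

\section{Introduction}

A continuous function $u$ on the circle $\T=\R/\Z$ belongs to the class $\U$ if each of the two series
\[
 \sum_{j\ge0}\widehat u(j)e(jx),\qquad \sum_{j<0}\widehat u(j)e(jx),
 \qquad\text{where } e(x)=e^{2\pi ix},
\]
converges uniformly. This is a Banach space with the norm
\[
 \norm{u}{\U}=\sup_{m\le n}\,\max_{x\in\T}\Big|\sum_{j=m}^n\widehat u(j)e(jx)\Big|.
\]
The \emph{conjugate function} $Hu$ has Fourier coefficients $-i\operatorname{sgn}(j)\widehat u(j)$, and its Fourier series is the \emph{conjugate series} of $u$. Thus $u\in\U$ if and only if its Fourier series and its conjugate series both converge uniformly. In that case $Hu$ is continuous, $\norm{u}{\infty}\le\norm{u}{\U}$ and $\norm{Hu}{\infty}\le2\norm{u}{\U}$.

Throughout, $|E|$ is the Lebesgue measure of $E\subset\T$, and $I(x,r)$ is the open arc with centre $x$ and radius $r$. A \emph{homeomorphism} is an orientation preserving homeomorphism of $\T$. We write $a\lesssim b$ when $a\le Cb$ with an absolute constant $C$.

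J.~P\'al \cite{Pal} and H.~Bohr \cite{Bohr} proved that a change of variable makes the Fourier series of any real continuous function converge uniformly. Real variable proofs were given by A.~A.~Saakyan \cite{Saa} and by J.-P.~Kahane and Y.~Katznelson \cite{KK}, and the latter covers compact families of complex functions. For the conjugate function there is the following result of \cite{JW}, for which \cite{Leb} gives a short proof.

\begin{thmA}[W.~Jurkat, D.~Waterman]\label{thm:JW}
For every real $f\in C(\T)$ there is a homeomorphism $h$ such that $H(f\circ h)$ is continuous and of bounded variation.
\end{thmA}

The Fourier coefficients of $f\circ h$ are then $O(1/|j|)$, so $f\circ h\in\U$ by the theorems of Fej\'er and Hardy. The homeomorphisms in all these results are in general singular. N.~N.~Luzin asked whether the one in the P\'al--Bohr theorem can be absolutely continuous (see \cite[Chapter IV, \S12]{Bari}, and \cite{KO2} for the history). This was answered in \cite{KO}.

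\begin{thmA}[G.~Kozma, A.~Olevski\u{\i}]\label{thm:KO}
For every real $f\in C(\T)$ and every $p<\infty$ there is an absolutely continuous homeomorphism $h$, with $h'\in L^p$, such that the Fourier series of $f\circ h$ converges uniformly.
\end{thmA}

Theorem \ref{thm:KO} concerns symmetric partial sums, and leaves open Luzin's question for the conjugate series. To our knowledge, it was not known whether an absolutely continuous change of variable can always make the conjugate function even bounded. Our main result settles both questions.

\begin{thm}\label{thm:main}
Let $f\in C(\T)$ be complex valued and let $0<\varepsilon\le1$. There is a $(1+\varepsilon)$-Lipschitz homeomorphism $h$, with absolutely continuous inverse, such that $f\circ h\in\U$ and
\begin{equation}\label{eq:main}
 \norm{f\circ h}{\U}\lesssim\log(2/\varepsilon)\,\norm{f}{\infty}.
\end{equation}
Moreover, given countably many continuous functions, a single such homeomorphism brings all of them into $\U$.
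\end{thm}

\begin{corl}
After a Lipschitz change of variable, every real continuous function on the circle is the real part of a power series that converges uniformly on the closed unit disc.
\end{corl}

As a by-product, $h$ can be taken Lipschitz in Theorem \ref{thm:KO}, which answers a question raised in \cite{KO}.

For the conjugate function we can give the exact form of \eqref{eq:main}. For $M>0$, let $\omega(M)$ be the harmonic measure, at the origin, of the two vertical sides of the rectangle $R_M=(-1,1)\times(-M,M)$. Separation of variables gives
\[
 1-\omega(M)=\frac4\pi\sum_{n\ge0}\frac{(-1)^n}{(2n+1)\cosh\big((2n+1)\pi M/2\big)}.
\]
In particular $\omega$ is continuous, and $1-\omega(M)\sim\frac8\pi e^{-\pi M/2}$ as $M\to\infty$.

\begin{thm}\label{thm:sharp}
Let $M>0$ and $L\ge1$.
\begin{enumerate}[(a)]
\item If $L>1/\omega(M)$, then for every real $f\in C(\T)$ with $\norm{f}{\infty}\le1$ there is an $L$-Lipschitz homeomorphism $h$, with absolutely continuous inverse, such that $f\circ h\in\U$ and $\norm{H(f\circ h)}{\infty}\le M$.
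\item If $L<1/\omega(M)$, then there is a real $f\in C(\T)$ with $\norm{f}{\infty}\le1$ such that $\norm{H(f\circ h)}{\infty}>M$ for every $L$-Lipschitz homeomorphism $h$.
\end{enumerate}
\end{thm}

For instance, $\omega(1)=1/2$, so $2$ is the critical Lipschitz constant for the inequality $\norm{H(f\circ h)}{\infty}\le\norm{f}{\infty}$. Part (b) also shows that the logarithm in \eqref{eq:main} has the correct order. The next result limits the regularity of $h$ and of its inverse.

\begin{thm}\label{thm:example}
Let $\rho$ be a continuous strictly increasing function on $[0,1]$ with $\rho(0)=0$. There are a real $f\in C(\T)$ and a dense set $D\subset\T$ such that $H(f\circ h)\notin L^\infty$ whenever the homeomorphism $h$ satisfies, for some $t\in D$,
\[
 \dist\big(h^{-1}(s),h^{-1}(t)\big)=O\big(\rho(\dist(s,t))\big),\qquad s\to t.
\]
\end{thm}

Take $\rho(s)=1/\log(e/s)$. A $C^1$ homeomorphism has a Lipschitz inverse on some arc, and a quasisymmetric one has a H\"older inverse. Hence neither class suffices in Theorem \ref{thm:main}. Nor can countable families be replaced there by compact ones. Indeed, an absolutely continuous homeomorphism $h$ has a finite positive derivative at some point $x$, and so it fails for a rotation of $f$ that moves a point of $D$ to $h(x)$.

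Finally, by a \emph{singular integral} we mean a bounded Fourier multiplier operator $T$ on $L^2(\T)$ such that $Tu(x)=\int K(x-t)u(t)\,dt$ for Lipschitz $u$ and $x$ outside the support of $u$. Here $K$ is locally integrable on $\T\setminus\{0\}$ and satisfies H\"ormander's condition
\begin{equation}\label{eq:hormander}
 \sup_{0<|s|\le1/4}\ \int_{2|s|\le|t|\le1/2}|K(t-s)-K(t)|\,dt<\infty.
\end{equation}

\begin{thm}\label{thm:singular}
Let $T_1,T_2,\dots$ be singular integrals, let $f\in C(\T)$ and let $\varepsilon>0$. There is a $(1+\varepsilon)$-Lipschitz homeomorphism $h$, with absolutely continuous inverse, such that every $T_i(f\circ h)$ is continuous.
\end{thm}

Theorem \ref{thm:KO} was proved by removing the randomness from a random homeomorphism step by step. We obtain $h$ from a fixed point theorem. We have an extra length $\delta$ to distribute, and we require that it be spent where a suitable maximal function of $f\circ h$ is largest. That maximal function is then at least some level $\theta$ on a set of measure at least $\delta$, so a distributional inequality bounds $\theta$. Above this level the variable has been stretched so much that $f\circ h$ is almost locally constant, and a maximum principle gives a bound everywhere. The use of the Carleson--Hunt theorem to reach a uniform estimate has a precedent in S.~V.~Kislyakov's form of Menshov's correction theorem \cite{Kis}, which has the same logarithm as \eqref{eq:main}. There the values of the function are changed on a small set.

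Section \ref{sec:prelim} contains the estimates for partial sums, and Section \ref{sec:fixed} the fixed point argument. We prove Theorem \ref{thm:main} in Section \ref{sec:main}, Theorem \ref{thm:sharp} in Section \ref{sec:sharp}, Theorem \ref{thm:example} in Section \ref{sec:example} and Theorem \ref{thm:singular} in Section \ref{sec:singular}. Section \ref{sec:open} lists some remaining questions.

\section{Preliminaries}\label{sec:prelim}

Let $A(\T)$ be the space of functions with $\norm{u}{A}=\sum_j|\widehat u(j)|<\infty$. Clearly $A(\T)\subset\U$. If $u$ is Lipschitz and $R\ge1$, splitting the sum at $|j|=R$ and applying the Cauchy--Schwarz inequality to the tail gives
\begin{equation}\label{eq:wiener}
 \norm{u}{A}\lesssim R\norm{u}{1}+R^{-1/2}\norm{u'}{2}.
\end{equation}
In particular, a uniformly convergent sequence with bounded Lipschitz constants converges in $A(\T)$. For $u\in A(\T)$ put
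\[
 P_nu(x)=\sum_{j\ge n}\widehat u(j)e(jx),\qquad Su(x)=\sup_{n\in\Z}|P_nu(x)|.
\]
The functions $P_nu$ are equicontinuous, so $Su$ is continuous. We also have
\[
 |Su-Sv|\le S(u-v)\le\norm{u-v}{A},\qquad \norm{u}{\U}\le2\norm{Su}{\infty}.
\]
We use Hunt's exponential estimate in Carleson's theorem \cite{Car,Hunt}.

\begin{thmA}[L.~Carleson, R.~Hunt]\label{thm:CH}
There are absolute constants $C,c>0$ such that, if $\norm{v}{\infty}\le1$ and $\lambda>0$, then
\[
 \Big|\Big\{x\in\T\colon\sup_{n\ge0}\Big|\sum_{|j|\le n}\widehat v(j)e(jx)\Big|>\lambda\Big\}\Big|\le Ce^{-c\lambda}.
\]
\end{thmA}

It follows that every $u\in A(\T)$ with $\norm{u}{\infty}\le1$ satisfies
\begin{equation}\label{eq:hunt}
 |\{Su>\lambda\}|\lesssim e^{-c\lambda},\qquad\lambda\in\R.
\end{equation}
Indeed, if $u$ is a trigonometric polynomial, choose $m$ so that $v(x)=e(mx)u(x)$ has positive spectrum. Each $|u-P_nu|$ is then the modulus of a symmetric partial sum of $v$, and Theorem \ref{thm:CH} applies. For general $u$, use the Fej\'er means, which are bounded by $1$ and converge to $u$ in $A(\T)$.

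The first lemma is the usual separation of a local and a distant part.

\begin{lemma}\label{lem:local}
Let $u$ be Lipschitz with $\norm{u}{\infty}\le1$, and let $0<d\le1/6$. If $|u'|\le1$ almost everywhere on $I(x,3d)$, then $|Su(x)-Su(y)|\lesssim1$ whenever $\dist(x,y)\le d$.
\end{lemma}

\begin{proof}
Take a $(1/d)$-Lipschitz function $0\le\chi\le1$ which equals $1$ on $I(x,2d)$ and vanishes outside $I(x,3d)$. Put $v=\chi u$ and $g=u-v$. Since $\norm{v}{1}\lesssim d$ and $\norm{v'}{2}\lesssim d^{-1/2}$, estimate \eqref{eq:wiener} with $R=1/d$ gives
\begin{equation}\label{eq:cutoff}
 \norm{v}{A}\lesssim1.
\end{equation}
So it is enough to estimate $|Sg(x)-Sg(y)|$. We have $2P_0w=w+iHw+\widehat w(0)$, and $H$ has kernel $\cot\pi t$. Apply this to $w(t)=g(t)e(-nt)$, which vanishes on $I(x,2d)$. For $\dist(x,y)\le d$ we get
\[
 2|P_ng(y)|=\Big|\widehat g(n)+i\int_\T g(t)e(-nt)\cot\pi(y-t)\,dt\Big|.
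\]
Therefore, uniformly in $n$,
\begin{align*}
 \big||P_ng(x)|-|P_ng(y)|\big|
 &\le\int_{\dist(t,x)\ge2d}|\cot\pi(x-t)-\cot\pi(y-t)|\,dt\\
 &\lesssim\int_{2d}^\infty\frac{d}{s^2}\,ds\lesssim1.\qedhere
\end{align*}
\end{proof}

Next we define a simple variant of the local maximal function of John and Str\"omberg (see \cite{Str}). Regard a real $\varphi\in C(\T)$ as a periodic function on $\R$, and set
\[
 N\varphi(a)=\sup\Big\{\min_{|y-x|\le r}\varphi(y)\colon r\ge0,\ |x-a|\le3r\Big\}.
\]

\begin{lemma}\label{lem:N}
The operator $N$ has the following properties.
\begin{enumerate}[(i)]
\item $N\varphi$ is continuous, $N\varphi\ge\varphi$, and $\norm{N\varphi-N\psi}{\infty}\le\norm{\varphi-\psi}{\infty}$.
\item $|\{N\varphi>\lambda\}|\le3|\{\varphi>\lambda\}|$ for every $\lambda$.
\item Suppose that $\Omega=\{N\varphi>\theta\}$ is not the whole circle. If $x\in\Omega$ and $3d=\dist(x,\T\setminus\Omega)$, then $\varphi(y)\le\theta$ for some $y$ with $\dist(x,y)\le d$.
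\end{enumerate}
\end{lemma}

\begin{proof}
The two inequalities in (i) are immediate. Since $N$ commutes with translations, the second one shows that $N\varphi$ is continuous. In (ii) we may assume that $\{\varphi>\lambda\}\ne\T$. If $N\varphi(a)>\lambda$, then some interval $[x-r,x+r]$ with $|x-a|\le3r$ lies in a component $J$ of $\{\varphi>\lambda\}$. Hence $a$ lies in the concentric triple of $J$, and (ii) follows by summing over the components. For (iii), take $a\notin\Omega$ at distance $3d$ from $x$. Then $\min_{|y-x|\le d}\varphi(y)\le N\varphi(a)\le\theta$.
\end{proof}

\begin{lemma}\label{lem:bound}
Let $u$ be Lipschitz with $\norm{u}{\infty}\le1$, let $0<\delta\le1$ and let $\theta\in\R$. Assume that $|\{NSu\ge\theta\}|\ge\delta$, that $\Omega=\{NSu>\theta\}$ is not the whole circle, and that $|u'|\le1$ almost everywhere on $\Omega$. Then
\[
 \norm{u}{\U}\lesssim\log(2/\delta).
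\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:N}(ii) and \eqref{eq:hunt},
\[
 \delta\le|\{NSu>\theta-1\}|\lesssim e^{-c\theta},
\]
so $\theta\lesssim\log(2/\delta)$. Outside $\Omega$ we have $Su\le NSu\le\theta$. If $x\in\Omega$, take $d$ and $y$ as in Lemma \ref{lem:N}(iii). Then $d\le1/6$ and $I(x,3d)\subset\Omega$, and Lemma \ref{lem:local} gives $Su(x)\le Su(y)+C\le\theta+C$ with $C$ absolute.
\end{proof}

\section{The Fixed Point Argument}\label{sec:fixed}

We need the following extension of Kakutani's theorem, proved in \cite{Fan} and \cite{Gli}.

\begin{thmA}[K.~Fan, I.~Glicksberg]\label{thm:FG}
Let $X$ be a nonempty compact convex subset of a Hausdorff locally convex space. Suppose that a nonempty convex set $B(\nu)\subset X$ is given for each $\nu\in X$, and that the graph of $B$ is closed in $X\times X$. Then $\nu\in B(\nu)$ for some $\nu\in X$.
\end{thmA}

The next theorem produces the hypotheses of Lemma \ref{lem:bound} for countably many functions at once. We write $C_\R(\T)$ for the real continuous functions with the uniform norm.

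\begin{thm}\label{thm:fixed}
For each $k$ in a countable set, let $g_k$ be a Lipschitz function on $\T$, let $\Phi_k\colon A(\T)\to C_\R(\T)$ be a continuous map, and let $\delta_k>0$ and $0<\eta_k\le1/2$. Assume that $\delta=\sum_k\delta_k<1$. Then there are a $(1-\delta)^{-1}$-Lipschitz homeomorphism $h$ with absolutely continuous inverse, and real numbers $\theta_k$, such that the functions $\varphi_k=\Phi_k(g_k\circ h)$ satisfy
\begin{enumerate}[(i)]
\item $|\{\varphi_k\ge\theta_k\}|\ge\delta_k$,
\item $h'\le\eta_k$ almost everywhere on $\{\varphi_k>\theta_k\}$,
\item $|\{\varphi_k\le\theta_k\}|\ge(1-\delta)/2$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the sets
\[
 X_k=\Big\{\sigma\in L^2(\T)\colon0\le\sigma\le1/\eta_k,\ \int_\T\sigma=\delta_k\Big\}
\]
with the weak topology. They are nonempty, convex, compact and metrisable, and so is their product $X=\prod_kX_k$. For $\nu=(\nu_k)\in X$ define
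\[
 w_\nu=1-\delta+\sum_k\nu_k,\qquad \Gamma_\nu(t)=\int_0^tw_\nu(s)\,ds.
\]
Since $w_\nu\ge1-\delta$ and $\int_\T w_\nu=1$, the function $\Gamma_\nu$ defines an absolutely continuous homeomorphism. Its inverse $h_\nu$ is $(1-\delta)^{-1}$-Lipschitz. Put
\[
 G_{k,\nu}=\big(\Phi_k(g_k\circ h_\nu)\big)\circ\Gamma_\nu.
\]

We claim that $\nu\mapsto G_{k,\nu}$ is continuous from $X$ to $C_\R(\T)$. Let $\nu^n\to\nu$ in $X$. For each $l$, the primitives of $\nu^n_l$ converge pointwise on $[0,1]$ and are $(1/\eta_l)$-Lipschitz, so they converge uniformly. They are bounded by $\delta_l$, which is summable. Hence $\Gamma_{\nu^n}\to\Gamma_\nu$ uniformly, and
\[
 \norm{h_{\nu^n}-h_\nu}{\infty}\le(1-\delta)^{-1}\norm{\Gamma_{\nu^n}-\Gamma_\nu}{\infty}\to0.
\]
The functions $g_k\circ h_{\nu^n}$ have Lipschitz constants bounded in $n$, so by \eqref{eq:wiener} they converge to $g_k\circ h_\nu$ in $A(\T)$. The claim follows from the continuity of $\Phi_k$ and the uniform continuity of $\Phi_k(g_k\circ h_\nu)$.

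Let $B_k(\nu)$ be the set of those $\sigma\in X_k$ that maximise $\int_\T G_{k,\nu}\,\sigma$, and let $B(\nu)=\prod_kB_k(\nu)$. This set is nonempty and convex. By the claim, $(\nu,\sigma)\mapsto\int_\T G_{k,\nu}\,\sigma$ is continuous on $X\times X_k$, so the graph of $B$ is closed. Theorem \ref{thm:FG} gives a point $\nu\in B(\nu)$. We fix it and drop it from the notation.

Let $\theta_k$ be the essential infimum of $G_k$ on $\{\nu_k>0\}$. Then, almost everywhere,
\begin{equation}\label{eq:levels}
 \nu_k=0\ \text{ on }\{G_k<\theta_k\},\qquad \nu_k=1/\eta_k\ \text{ on }\{G_k>\theta_k\}.
\end{equation}
The first assertion holds by definition. If the second one failed, the set $\{G_k>\theta_k+2s,\ \nu_k<1/\eta_k\}$ would have positive measure for some $s>0$. We could then move a little mass to it from the set $\{G_k<\theta_k+s,\ \nu_k>0\}$, which also has positive measure, and stay in $X_k$. This would increase $\int_\T G_k\nu_k$, which is impossible.

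Since $G_k=\varphi_k\circ\Gamma$, the first part of \eqref{eq:levels} gives
\[
 |\{\varphi_k\ge\theta_k\}|=\int_{\{G_k\ge\theta_k\}}w\ge\int_\T\nu_k=\delta_k,
\]
which is (i). By the second part, $w\ge1/\eta_k$ almost everywhere on the open set $\{G_k>\theta_k\}$. Hence $h$ is locally $\eta_k$-Lipschitz on $\{\varphi_k>\theta_k\}$, which is (ii). Finally, (iii) follows from
\[
 1=\int_\T h'\le\frac12+\frac{|\{\varphi_k\le\theta_k\}|}{1-\delta}.\qedhere
\]
\end{proof}

\section{From Polynomials to Continuous Functions}\label{sec:main}

Suppose that, for some index $k$ in Theorem \ref{thm:fixed}, the data satisfy
\begin{equation}\label{eq:data}
 \norm{g_k}{\infty}\le1,\qquad \Phi_k=NS,\qquad \eta_k\norm{g_k'}{\infty}\le1.
\end{equation}
This choice of $\Phi_k$ is allowed by Lemma \ref{lem:N}(i). Conclusions (i)--(iii) of Theorem \ref{thm:fixed} show that $u=g_k\circ h$ satisfies the hypotheses of Lemma \ref{lem:bound}. Consequently
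\begin{equation}\label{eq:piece}
 \norm{g_k\circ h}{\U}\lesssim\log(2/\delta_k).
\end{equation}
This bound depends neither on the Lipschitz constant of $g_k$ nor on the data for the other indices.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f_1,f_2,\dots$ be continuous functions, with $f_1=f$. By homogeneity we may assume that $\norm{f_i}{\infty}\le1$ for all $i$. Choose trigonometric polynomials $p_{i,j}$ with $p_{i,0}=0$ and $\norm{f_i-p_{i,j}}{\infty}\le2^{-j}$. Taking differences, we obtain
\begin{equation}\label{eq:series}
 f_i=3\sum_{j\ge1}2^{-j}g_{i,j},
\end{equation}
where the $g_{i,j}$ are trigonometric polynomials with $\norm{g_{i,j}}{\infty}\le1$.

Put $\delta=\varepsilon/(1+\varepsilon)$, so that $(1-\delta)^{-1}=1+\varepsilon$. Apply Theorem \ref{thm:fixed} to all the pairs $(i,j)$ with $i,j\ge1$, taking $\delta_{i,j}=2^{-i-j}\delta$ and the other data as in \eqref{eq:data}. Each $g_{i,j}\circ h$ is Lipschitz and therefore belongs to $\U$. By \eqref{eq:piece},
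\[
 \sum_{j\ge1}2^{-j}\norm{g_{i,j}\circ h}{\U}
 \lesssim\sum_{j\ge1}2^{-j}\big(i+j+\log(2/\varepsilon)\big)
 \lesssim i+\log(2/\varepsilon).
\]
Thus the series \eqref{eq:series}, composed with $h$, converges in $\U$. Its sum is $f_i\circ h$, and the case $i=1$ gives \eqref{eq:main}.
\end{proof}

\section{The Sharp Constant}\label{sec:sharp}

For the conjugate function, both steps in the proof of Lemma \ref{lem:bound} have exact versions. The first uses a harmonic measure argument of the kind introduced by B.~Davis \cite{Dav}. We identify $\T$ with the boundary of the unit disc. For real $u$, the Poisson extension $F$ of $u+iHu$ is analytic and $F(0)$ is real. If $u$ is Lipschitz, then $F$ is continuous on the closed disc.

\begin{lemma}\label{lem:distribution}
If $u$ is real and Lipschitz with $\norm{u}{\infty}<1$, then $|\{|Hu|\ge M\}|\le1-\omega(M)$ for every $M>0$.
\end{lemma}

\begin{proof}
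Let $V$ be the harmonic measure in $R_M$ of the two horizontal sides, and extend it by the value $1$ to the rest of the strip $\{|\operatorname{Re}z|<1\}$. The extension is continuous and superharmonic, and $F$ maps the closed disc into the strip. With $a=F(0)$ we get
\[
 |\{|Hu|\ge M\}|\le\int_\T V\circ F\le V(a).
\]
It remains to check that $V(a)\le V(0)=1-\omega(M)$. By symmetry we may assume that $0<a<1$. The inequality $V(x+iy)\le V(a-x+iy)$ holds on the four open sides of the rectangle $(a/2,1)\times(-M,M)$. Both functions are bounded and harmonic there, so it holds inside. Now take $x+iy=a$.
\end{proof}

\begin{lemma}\label{lem:maximum}
Let $u$ be real and Lipschitz, and let $E\subset\T$ be closed with $|E|>0$. If $|u'|\le\tau$ almost everywhere outside $E$, then
\[
 \norm{Hu}{\infty}\le\max_E|Hu|+\tau/|E|.
\]
\end{lemma}

\begin{proof}
Let $v$ be a real Lipschitz function on $\T$ with $v'=u'$ outside $E$ and $v'=-|E|^{-1}\int_{\T\setminus E}u'$ on $E$. Then $|v'|\le\tau/|E|$, and the Cauchy--Schwarz inequality gives
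\[
 \norm{Hv}{\infty}\le\sum_{j\ne0}|\widehat v(j)|\le\frac{\norm{v'}{2}}{\sqrt{12}}\le\frac{\tau}{2|E|}.
\]
The function $u_0=u-v$ is constant on each component of $\T\setminus E$. Let $F_0$ be the Poisson extension of $u_0+iHu_0$, and extend $\operatorname{Im}F_0$ to the exterior of the disc by $\operatorname{Im}F_0(1/\bar z)$. The extension is continuous on the Riemann sphere and, by Schwarz reflection, harmonic outside $E$. The maximum principle gives $\norm{Hu_0}{\infty}=\max_E|Hu_0|$. Hence $\norm{Hu}{\infty}\le\max_E|Hu|+2\norm{Hv}{\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We start with (a). Put $\delta=1-1/L$. Since $\omega$ is continuous, we can fix $0<M_0<M$ and $\delta_0$ with
\[
 1-\omega(M_0)<\delta_0<\delta.
\]
Let $\delta_k=2^{-k}(\delta-\delta_0)$ for $k\ge1$, and let $\tau>0$ be a small number to be chosen. Choose real trigonometric polynomials $p_k$, $k\ge0$, with $\norm{f-p_k}{\infty}\le2^{-k-2}\tau$ and $\norm{p_0}{\infty}<1$. Taking differences, we write
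\[
 f=g_0+\tau\sum_{k\ge1}2^{-k}g_k,
\]
where $g_0=p_0$ and $\norm{g_k}{\infty}\le1$. Apply Theorem \ref{thm:fixed} with the data \eqref{eq:data} for $k\ge1$, and with $\Phi_0u=|Hu|$ and $\eta_0\norm{g_0'}{\infty}\le\tau$. The resulting homeomorphism $h$ is $L$-Lipschitz. By \eqref{eq:piece}, $f\circ h\in\U$, and $u=g_0\circ h$ satisfies
\[
 \norm{H(f\circ h)-Hu}{\infty}\le2\norm{f\circ h-u}{\U}\le C_1\tau,
\]
where $C_1$ depends only on $\delta-\delta_0$.

If we had $\theta_0\ge M_0$, then Theorem \ref{thm:fixed}(i) and Lemma \ref{lem:distribution} would give $\delta_0\le1-\omega(M_0)$. Hence $\theta_0<M_0$. By Theorem \ref{thm:fixed}(ii) and (iii), the closed set $E=\{|Hu|\le\theta_0\}$ has measure at least $1/(2L)$, and $|u'|\le\tau$ almost everywhere outside it. Lemma \ref{lem:maximum} now yields
\[
 \norm{H(f\circ h)}{\infty}\le M_0+(2L+C_1)\tau,
\]
which is less than $M$ if $\tau$ is small enough.

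We turn to (b). Choose $\tau>0$ with $L\omega(M)<1-2\tau$. Let $f\colon\T\to[-1,1]$ be continuous, equal to $1$ on an arc of length $1/2-\tau$, and equal to $-1$ on another arc of that length. Suppose that $h$ is an $L$-Lipschitz homeomorphism and that $u=f\circ h$ satisfies $\norm{Hu}{\infty}\le M$. Each of the sets $\{u=1\}$ and $\{u=-1\}$ has measure at least $(1-2\tau)/(2L)$. The Poisson extension $F$ of $u+iHu$ maps the open disc into $(-1,1)\times[-M,M]$. Replacing $u$ by $-u$ if necessary, we may assume that $a=F(0)\le0$.

Take $M_1>M$, and let $W$ be the harmonic measure in $R_{M_1}$ of the right side. The function $W\circ F$ is positive, bounded and harmonic, and has radial limit $1$ almost everywhere on $\{u=1\}$. Hence $|\{u=1\}|\le W(a)$. Comparing boundary values on the rectangle $(-1-a,1)\times(-M_1,M_1)$ shows that $W(z+a)\le W(z)$ there. Therefore
\[
 \frac{1-2\tau}{2L}\le W(a)\le W(0)=\frac{\omega(M_1)}{2}.
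\]
Letting $M_1$ decrease to $M$, we contradict the choice of $\tau$.
\end{proof}

\section{The Regularity of the Inverse}\label{sec:example}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Choose numbers $s_j\in(0,1/2)$ decreasing to $0$ with $\rho(s_j)\le\exp(-2^j)$, and put $\psi=\sum_{j\ge1}2^{-j}s_j^{-1}\chi_{(0,s_j)}$. Then $\psi$ is integrable, while
\begin{equation}\label{eq:diverge}
 \int_0^r\psi(s)\log\frac1{\rho(s)}\,ds=\infty,\qquad0<r\le s_1,
\end{equation}
because each $j$ with $s_j<r$ contributes at least $1$. Let $\{t_n\}$ be a dense sequence in $(0,1/2)$. Put $D=\{\pm t_n\}$ and
\[
 f(t)=\sum_{n\ge1}2^{-n}\int_0^{|t|}\psi(|s-t_n|)\,ds,\qquad|t|\le1/2.
\]
This is an absolutely continuous function on $\T$ which increases on $(0,1/2)$ and decreases on $(-1/2,0)$.

Let $h$ be a homeomorphism and let $\Gamma=h^{-1}$. The derivative of $f\circ h$ in the sense of distributions is the image of the measure $f'(s)\,ds$ under $\Gamma$. The nonnegative kernel $\kappa(y)=-\log|\sin\pi y|$ has Fourier coefficients $1/(2|j|)$ for $j\ne0$. Comparing Fourier coefficients, we find that for almost every $x$
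\[
 -\pi H(f\circ h)(x)=\int_0^{1/2}\kappa(x-\Gamma(s))|f'(s)|\,ds-\int_{-1/2}^0\kappa(x-\Gamma(s))|f'(s)|\,ds.
\]
Suppose that the hypothesis on $h$ holds at $t=t_n$, the case $t=-t_n$ being symmetric. The second integral is bounded for $x$ near $\Gamma(t)$. The first one is infinite at $x=\Gamma(t)$ by \eqref{eq:diverge}, so by Fatou's lemma it tends to infinity as $x\to\Gamma(t)$. Hence $H(f\circ h)$ is not essentially bounded.
\end{proof}

\section{An Application to Singular Integrals}\label{sec:singular}

The following proof does not use Theorem \ref{thm:CH}. In particular, continuity of the conjugate function after a Lipschitz change of variable does not depend on Carleson's theorem.

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Let $T$ be a singular integral, and let $C_T$ denote constants that depend only on $T$. Since its multiplier is bounded, $T$ is bounded on $A(\T)$. Hence $\Phi u=N(|Tu|)$ defines a continuous map from $A(\T)$ to $C_\R(\T)$.

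Lemma \ref{lem:local} holds with $|Tu|$ in place of $Su$ and with the bound $C_T$. Indeed, in the decomposition $u=v+g$ used there, \eqref{eq:cutoff} bounds $\norm{Tv}{\infty}$ and \eqref{eq:hormander} bounds $|Tg(x)-Tg(y)|$. In place of \eqref{eq:hunt}, Chebyshev's inequality gives $|\{|Tu|>\lambda\}|\le C_T\lambda^{-2}$ for $\lambda>0$ and $\norm{u}{\infty}\le1$. So if the hypotheses of Lemma \ref{lem:bound} hold with $\Phi u$ in place of $NSu$, its proof gives
\[
 \norm{Tu}{\infty}\le C_T\,\delta^{-1/2}.
\]

Assume now that $\norm{f}{\infty}\le1$, and write $f=3\sum_{j\ge1}2^{-j}g_j$ as in \eqref{eq:series}. Apply Theorem \ref{thm:fixed} to the pairs $(i,j)$ with
\[
 g_{i,j}=g_j,\quad \Phi_{i,j}u=N(|T_iu|),\quad
 \delta_{i,j}=\frac{2^{-i-j}\varepsilon}{1+\varepsilon},\quad \eta_{i,j}\norm{g_j'}{\infty}\le1.
\]
We obtain $\norm{T_i(g_j\circ h)}{\infty}\le C\,2^{j/2}$ with $C$ independent of $j$. Thus the series $3\sum_j2^{-j}T_i(g_j\circ h)$ of continuous functions converges uniformly. Its sum in $L^2$ is $T_i(f\circ h)$.
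\end{proof}

\section{Open Problems}\label{sec:open}

\textbf{1.} Theorem \ref{thm:sharp} identifies the critical Lipschitz constant $1/\omega(M)$. We do not know whether the conclusion of part (a) holds when $L$ equals this value.

\medskip

\textbf{2.} By Theorem \ref{thm:sharp}, the best bound for the conjugate function under $(1+\varepsilon)$-Lipschitz changes of variable is $\frac2\pi\log(1/\varepsilon)+O(1)$ as $\varepsilon\to0$. For the norm of $\U$ we have found only the order of growth, and the asymptotic constant in \eqref{eq:main} remains to be determined.

\medskip

\textbf{3.} Let $f$ be continuous on $\T^d$, with $d\ge2$. Is there a Lipschitz homeomorphism $h$ of $\T^d$ such that the Riesz transforms of $f\circ h$ are continuous? The proof of Theorem \ref{thm:fixed} uses the fact that, on the circle, one can stretch an arbitrary open set without compressing the rest by more than a fixed factor. It does not provide a way to stretch such a set in all directions at once.

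\end{document}
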